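\documentclass[a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\real}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tv}{tv}

\title{Anchored Fences and the Steiner Ratio with Obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A network among polygonal objects in the plane is \emph{anchored} if it bends and branches only at corners of the objects and at prescribed terminals.
We show that every network can be replaced by an anchored one that contains all its paths and cycles up to homotopy and is at most $2/\sqrt3$ times as long.
This factor is best possible.
As a first consequence, the best fence along segments between corners is within a factor $2/\sqrt3$ of the optimum of GEOMETRIC $k$-CUT.
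This closes the gap between $2/\sqrt3$ and $4/3$ left by Abrahamsen, Giannopoulos, L\"offler, and Rote.
As a second consequence, the Euclidean Steiner ratio with obstacles is $\sqrt3/2$.
This settles a conjecture of Razaghpour, and the special case without obstacles is the Gilbert--Pollak conjecture.
The proof lifts a Steiner tree to a convex function, obtains a triangulation from the lifting, and rounds a fractional multiway cut in the dual tree of that triangulation.
\end{abstract}

\section{Introduction}

\subparagraph{Problem Definition.}
Consider finitely many simple polygons with pairwise disjoint interiors, the \emph{objects}.
A point or a segment is \emph{free} if it avoids the interiors of all objects.
Let $N$ be a finite nonempty set of free points that includes all corners of the objects.
The points of $N$ are the \emph{anchors}.

A \emph{network} $X$ is a finite union of free segments with arbitrary endpoints, and $|X|$ is its length.
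An \emph{anchored graph} $H$ is a graph on the vertex set $N$ whose edges are free segments, and $|H|$ is the sum of their lengths.
Edges of $H$ may cross, but a walk in $H$ can change edges only at an anchor.
We say that $H$ \emph{carries} $X$ if
\begin{itemize}
\item[(C1)] every path in $X$ between two anchors is homotopic, with fixed endpoints, to a walk in $H$, and
\item[(C2)] every non-contractible closed curve in $X$ is homotopic to a closed walk in $H$.
\end{itemize}
All homotopies take place in the set of free points.
Such a graph connects all anchors that $X$ connects, and it separates all objects that $X$ separates.
We ask how much longer than $X$ it has to be.
Two instances of this question have been studied.

The first concerns fences.
In GEOMETRIC $k$-CUT, introduced by Abrahamsen, Giannopoulos, L\"offler, and Rote~\cite{AGLR}, each object has one of $k$ colors.
A \emph{fence} is a network that separates all objects of different colors, and one looks for a shortest fence $F^\star$.
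To make the problem discrete, they consider the arrangement $\mathcal A$ of all free segments between corners and the shortest fence $F_{\mathcal A}$ contained in it.
They proved $|F_{\mathcal A}|\le\frac43|F^\star|$, gave instances where the ratio approaches $2/\sqrt3\approx1.1547$, and expressed the belief that their upper bound is not tight.

The second concerns Steiner trees.
Gilbert and Pollak~\cite{GP} conjectured in 1968 that, without obstacles, a minimum spanning tree is at most $2/\sqrt3$ times as long as a Steiner minimal tree.
Du and Hwang~\cite{DH} published a proof by a minimax argument, in which gaps were later found~\cite{IKMS,IT12}.
Chung and Graham~\cite{CG} proved the factor $1/0.824$, and Ke et al.~\cite{Ke} recently reached $1/0.8559$ with computer assistance.
Razaghpour~\cite{Raz} studied trees among obstacles whose Steiner points are restricted to corners, and called them anchored.
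She showed that obstacles do not change the worst-case ratio in the rectilinear metric.
She conjectured the same for the Euclidean metric and proved it for three terminals.
For any number of terminals, we know of no bound better than the factor $4/3$ that follows from the argument in~\cite{AGLR}.

With obstacles, the question is no longer about spanning trees.
A spanning tree of the terminals whose edges are shortest free paths can be almost twice as long as the optimum.
This happens when the terminals lie at the ends of many narrow corridors with a common center.
A good anchored tree has to branch at some corners and ignore others, so it solves a Steiner problem in a graph.
Moreover, the minimax approach relies on the fact that two minimum spanning trees never cross, whereas two shortest anchored trees can cross.

\subparagraph{Our Results.}
We prove that every network $X$ is carried by an anchored graph of length at most $\frac2{\sqrt3}|X|$ (Theorem~\ref{thm:main}).

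In Section~\ref{sec:structure}, we reduce the claim to a single tree with angles $2\pi/3$ inside a polygon that may overlap itself.
In Section~\ref{sec:tree}, we anchor such a tree.
This is the main part of the proof.
In Section~\ref{sec:approx}, we derive the tight bound $|F_{\mathcal A}|\le\frac2{\sqrt3}|F^\star|$ (Theorem~\ref{thm:fence}), which also holds when an arbitrary set of pairs of objects has to be separated.
We further obtain the conjectures of Razaghpour and of Gilbert and Pollak (Theorem~\ref{thm:steiner}).
No earlier bound on the Steiner ratio is used.

Several of our tools are known.
Lifting a framework in equilibrium to a piecewise affine function goes back to Maxwell~\cite{Max}.
Locally convex liftings of polygons and their edge flips were studied by Aichholzer et al.~\cite{AAKB}.
Self-overlapping polygons around a Steiner tree and a comparison with the triangular lattice appear in the work of Du and Hwang~\cite{DH}.
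Ivanov and Tuzhilin~\cite{IT94} describe Steiner trees by dual tilings with equilateral triangles.
The planar duality between Steiner trees and multiway cuts is used by Chen and Wu~\cite{CW}, and our fractional cuts are those of C\u{a}linescu, Karloff, and Rabani~\cite{CKR}.
The new step is that the gradients of a suitable interpolation of the lifting define a fractional multiway cut of the right cost (Lemmas~\ref{lem:sum} and~\ref{lem:fractional}).

\section{Structure of Optimal Networks}\label{sec:structure}

Throughout the paper, $\kappa:=2/\sqrt3$.
Let $D$ be the set of free points in the convex hull of $N$.
We fix a triangulation of the hull with vertex set $N$ in which every side of an object is a union of edges.
Then $D$ is a subcomplex of this triangulation.
Every point of $D\setminus N$ has a convex neighborhood in $D$, namely a disk, a half-disk, or a segment.

In this section, $X$ is a connected network, regarded as a plane graph.
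We shorten $X$ as far as possible, allowing it to cross and overlap itself.
A \emph{drawing} is a continuous map $\gamma\colon\Gamma\to D$ from a finite connected multigraph $\Gamma$.
Its length is the sum of the lengths of the curves that represent the edges.
The \emph{cycle rank} of a graph is the dimension of its cycle space.
A drawing is \emph{admissible} if
\begin{itemize}
\item the cycle rank of $\Gamma$ is at most that of $X$,
\item for each anchor $v\in X$, there is a designated \emph{pinned} node of $\Gamma$ that is mapped to $v$, and
\item (C1) and (C2) hold for the images of walks in $\Gamma$, where the walks in (C1) join pinned nodes.
\end{itemize}
We always contract parts of edges on which $\gamma$ is constant, and we delete loops of length zero.
If we cut $\Gamma$ at all points that are mapped to anchors, it falls into \emph{pieces}.
Each end of an edge at a cut point becomes a separate leaf of its piece.

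The next two lemmas adapt the structural results for fences in~\cite[Section~2]{AGLR} to drawings.

\begin{lemma}\label{lem:local}
There is a shortest admissible drawing, and its length is at most $|X|$.
Every shortest admissible drawing of positive length has finitely many pieces.
Each piece is either a segment between two anchors or has the following properties.
\begin{itemize}
\item[(a)] Its edges are straight and its leaves are mapped to anchors. It has at least one inner node, and at every inner node three edges meet at angles of $2\pi/3$.
\item[(b)] All its points except the leaves are mapped to the interior of $D\setminus N$.
\end{itemize}
\end{lemma}

\begin{proof}
Move each point of $X$ straight to the nearest point of the convex hull of $N$.
This homotopy stays free, fixes the anchors, and does not increase the length.
It yields an admissible drawing.

A drawing remains admissible when we remove unpinned leaves and suppress unpinned nodes of degree two.
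After that, only finitely many graphs $\Gamma$ are possible.
By the Arzel\`a--Ascoli theorem, a minimizing sequence with edges parameterized at constant speed has a uniformly convergent subsequence.
Length is lower semicontinuous.
Two sufficiently close maps into the finite complex $D$ are homotopic relative to the points where they agree.
Hence the limit is a shortest admissible drawing.

Consider any shortest admissible drawing.
Away from $N$, its edges are straight, because $D$ is locally convex there.
Consecutive visits of an edge to $N$ are thus joined by a segment between distinct anchors, so there are only finitely many visits.

Let $x$ be a node that is not mapped to an anchor.
It is not a leaf, since a leaf could be pruned.
If two edges at $x$ formed an angle smaller than $2\pi/3$, we could replace short initial parts of equal length by the shortest tree that connects their three endpoints.
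This keeps the drawing admissible and shortens it.
So $x$ has degree three and angles $2\pi/3$, or it has degree two.
In the latter case the angle is $\pi$, since there is no shortcut, and we suppress~$x$.
This proves~(a).

Three edges at angles $2\pi/3$ do not fit into a half-disk, so the inner nodes lie in the interior of $D$.
Suppose that an edge of the piece meets the boundary of $D$ at a point other than its endpoints.
Then it runs along a boundary edge of $D$.
It passes through no anchor and has an inner node as an endpoint, so this node lies on the same boundary edge.
This contradiction proves~(b).
\end{proof}

\begin{lemma}\label{lem:trees}
There is a shortest admissible drawing in which every piece is a tree.
\end{lemma}

\begin{proof}
Among the shortest admissible drawings, choose one that minimizes the sum of the cycle ranks of its pieces.
Suppose that a piece contains a cycle $C$.
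Orient $C$, and shift the line of each of its edges to the left by the same distance $t$.
At a node of $C$, the third edge lies on the line that bisects the angle of $C$.
The node therefore slides along the line of the third edge.
All edges keep their directions, and their lengths are affine functions of $t$.
By Lemma~\ref{lem:local}(b), the drawing stays admissible for small $t$ of either sign.
Its length is therefore constant.

Increase $t$ until $C$ meets an anchor, $C$ meets the boundary of $D$, or some edge shrinks to a point.
This must happen, since $D$ is bounded.
The result is again a shortest admissible drawing.
If $C$ meets an anchor, or if a cycle has shrunk to a point, then the sum of the cycle ranks of the pieces has decreased, contrary to our choice.
Otherwise, either a nontrivial subtree has shrunk to a node of degree at least four away from $N$, or property~(b) fails.
Both contradict Lemma~\ref{lem:local}.
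\end{proof}

We now unfold the surroundings of a piece.
An \emph{immersed polygon} is a closed disk $P$, glued from finitely many nondegenerate Euclidean triangles in a tree-like pattern, together with a continuous map $\varphi\colon P\to\real^2$.
The map $\varphi$ is an isometry on each triangle, and it sends adjacent triangles to opposite sides of their common edge.
All vertices of the triangles lie on the boundary $\partial P$, and they are the \emph{vertices} of $P$.
The angle at a vertex may be equal to $\pi$ or larger than $2\pi$.

We use $\varphi$ to speak of lengths and directions in $P$.
A subset of $P$ is a \emph{segment}, or is \emph{convex}, if $\varphi$ maps it homeomorphically onto a segment or a convex set, respectively.
An \emph{affine function} on $P$ has the form $a(x)=\langle\xi,\varphi(x)\rangle+b$, and its gradient is $\nabla a=\xi$.
A \emph{triangulation} of $P$ is any edge-to-edge subdivision into nondegenerate triangles with the same vertex set as $P$.
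Its edges are the \emph{sides} of $P$ and some \emph{diagonals}.

By a \emph{Steiner tree in $P$} we mean an embedded tree with straight edges and at least one inner node, such that three edges meet at angles of $2\pi/3$ at each inner node, the leaves are vertices of $P$, and all other points lie in the interior of $P$.
The polygon may have further vertices that are not leaves.

\begin{lemma}\label{lem:unfold}
Consider a piece of the drawing from Lemma~\ref{lem:trees} that is not a segment.
There is an immersed polygon $P$ with $\varphi(P)\subseteq D$, all of whose vertices are mapped to anchors, such that the piece is the image under $\varphi$ of a Steiner tree in $P$.
\end{lemma}

\begin{proof}
The interior of $D\setminus N$ consists of open triangles and open edges between them.
Hence the universal cover of each of its components consists of copies of these triangles, glued in a tree-like pattern.
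The piece without its leaves is simply connected, so by Lemma~\ref{lem:local}(b) it lifts to such a cover.
The lift meets the closures of finitely many triangles, and these form a subtree of the pattern.
Gluing the corresponding closed triangles gives $P$.
The lift lies in the interior of $P$, and it extends continuously to the leaves, which go to vertices of $P$.

Suppose that two distinct points $x,y$ of the piece have the same image in $P$.
As $P$ is a disk, the path from $x$ to $y$ in the piece is drawn as a contractible closed curve.
Identify $x$ and $y$ in $\Gamma$, unless they already coincide there, and delete a short open arc of this path.
The graph stays connected, and its cycle rank does not increase.
A walk through the deleted arc can be rerouted along the rest of the closed curve without changing its homotopy class.
We obtain a shorter admissible drawing, a contradiction.
So the lift is embedded.
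\end{proof}

\section{Anchoring a Single Tree}\label{sec:tree}

\begin{theorem}\label{thm:tree}
Let $T$ be a Steiner tree in an immersed polygon $P$.
Some triangulation of $P$ contains a tree $\bar T$ that connects all leaves of $T$ and satisfies $|\bar T|\le\kappa|T|$.
\end{theorem}

The proof occupies this section.
We call the components of $P\setminus T$ the \emph{faces}, and we use them as colors.
The relative interior of each side $e$ of $P$ lies in one face $F(e)$, which is the color of $e$.
We will choose a triangulation and give its edges weights $\omega_e\ge0$ with $\sum_e\omega_e|e|=|T|$.
Then we color the triangles at random in such a way that an edge $e$ lies between different colors with probability at most $\kappa\omega_e$.
The edges between different colors will connect the leaves.

\subsection{Lifting the tree to a convex function}

For an interior point $p$ of $P$, the \emph{faces at $p$} are the faces whose closure contains $p$.

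\begin{lemma}\label{lem:lift}
There are a continuous function $f\colon P\to\real$ and a lattice $L$ of equilateral triangles with side length $1$ with the following properties.
\begin{itemize}
\item[(a)] On each face $F$, the function $f$ agrees with an affine function $f_F$ whose gradient $g_F$ is a point of $L$.
\item[(b)] If an edge of $T$ lies between the faces $F$ and $F'$, then $g_{F'}-g_F$ is its unit normal pointing into $F'$.
\item[(c)] Near an interior point $p$, the function $f$ is the maximum of the functions $f_F$ for the faces $F$ at $p$. Their gradients form a vertex, an edge, or a triangle of $L$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with the zero function in one face and continue it along paths in the interior of $P$.
Whenever a path crosses an edge of $T$, add the signed distance from the line of that edge, counted positively on the side that is entered.
At an inner node, the three lines are concurrent and the three unit normals sum to zero.
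Going around the node therefore adds zero.
Since the interior of $P$ is simply connected, we obtain a well-defined continuous function.
It extends continuously to $\partial P$ and satisfies~(b).

As $T$ is connected, any two of its edges make an angle that is a multiple of $\pi/3$.
Their unit normals are thus among the six shortest vectors of a single triangular lattice, which gives~(a).
If $F$ and $F'$ are distinct faces at $p$, they share an edge near $p$, and locally $F$ lies on one side of the line of that edge.
Hence $f_F\ge f_{F'}$ on $F$ near $p$, and $\|g_F-g_{F'}\|=1$.
This gives~(c).
\end{proof}

By (c), the function $f$ is convex on every convex subset of the interior of $P$.
By continuity, it is also convex on every triangle contained in $P$.

\subsection{Choosing the triangulation}

For a triangulation of $P$, let $h$ be the function that is affine on each triangle and equals $f$ at the vertices.
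Since $f$ is convex on each triangle and affine on each side, we have
\begin{equation}\label{eq:hf}
h\ge f\ \text{ on }P,\qquad h=f\ \text{ on }\partial P.
\end{equation}

\begin{lemma}\label{lem:triang}
There is a triangulation $\Delta$ of $P$ for which $h$ is convex across every diagonal.
\end{lemma}

\begin{proof}
A segment between two vertices crosses each diagonal of a fixed triangulation at most once, and it is determined by its endpoints and the diagonals it crosses.
So $P$ has finitely many triangulations.
Let $\Delta$ minimize $\int_Ph$.

Suppose that $h$ is not convex across the diagonal $xy$ between the triangles $bxy$ and $dxy$.
If $a$ is the affine function that agrees with $f$ at $b,x,y$, this means $f(d)<a(d)$.
If the two triangles form a strictly convex quadrilateral, then replacing $xy$ by $bd$ decreases $\int_Ph$, which is impossible.

Hence the quadrilateral has an angle of at least $\pi$ at $x$ or $y$, say at $x$.
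The ray from $b$ through $x$ meets the segment $yd$ in a point $q\ne y$, and the triangle $bqy$ lies in the quadrilateral.
The function $f-a$ is convex on $yd$, zero at $y$, and negative at $d$.
It is therefore negative at $q$.
But it is also convex on $bq$ and zero at both $b$ and $x$, so it is nonnegative at $q$.
This is a contradiction.
\end{proof}

We fix this triangulation.
Then $h$ is convex on every convex subset of the interior of $P$.

The \emph{dual tree} of $\Delta$ has a node for each triangle and an \emph{outer node} for each side.
Every edge $e$ of $\Delta$ corresponds to the edge of the dual tree between the two nodes that $e$ separates.
We give each node $\tau$ an affine function $a_\tau$.
For a triangle, it is the function that agrees with $h$ on the triangle.
For the outer node of a side $e$, it is $f_{F(e)}$.
If the edge $e$ separates the nodes $\tau$ and $\tau'$, we define
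\[
\omega_e:=\|\nabla a_\tau-\nabla a_{\tau'}\|.
\]
The two functions agree on $e$, so the difference of their gradients is perpendicular to $e$.

\begin{lemma}\label{lem:sum}
$\sum_{e}\omega_e|e|=|T|$, where the sum runs over all edges of $\Delta$.
\end{lemma}

\begin{proof}
Cut $P$ along $\Delta$ and $T$ into polygonal cells.
On each cell, $\nabla(h-f)$ is constant, so its total outward flux through the boundary of the cell is zero.
We add these equations and group the terms by edges.

When we cross a diagonal $e$, the normal derivative of $h$ increases by $\omega_e$, by Lemma~\ref{lem:triang}.
The two sides of $e$ together thus contribute $-\omega_e|e|$.
When we cross an edge of $T$, the normal derivative of $f$ increases by $1$, so this edge contributes its length.
If a diagonal overlaps an edge of $T$, these contributions add.
Along a side $e$, the gradient of $h-f$ has length $\omega_e$, and it points inward by~\eqref{eq:hf}.
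So the side contributes $-\omega_e|e|$.
In total, $|T|-\sum_e\omega_e|e|=0$.
\end{proof}

\subsection{Coloring the triangles fractionally}

For two probability distributions $\mu,\nu$ with finite support, let $\tv(\mu,\nu):=\frac12\sum_i|\mu_i-\nu_i|$ be their total variation distance.
Let $\delta_F$ be the distribution concentrated on the face $F$.
Our goal is the following lemma, which we prove at the end of this subsection.

\begin{lemma}\label{lem:fractional}
Each node $\tau$ of the dual tree can be given a probability distribution $\lambda_\tau$ on the faces such that the outer node of every side $e$ gets $\delta_{F(e)}$, and
\[
\tv(\lambda_\tau,\lambda_{\tau'})\le\kappa\,\omega_e
\]
whenever the edge $e$ separates $\tau$ and $\tau'$.
\end{lemma}

We will take for $\lambda_\tau$ the barycentric coordinates of $\nabla a_\tau$ in the lattice $L$.
However, different faces can have the same gradient, so we have to decide which face a lattice point stands for.
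To do so, we lower the graph of $a_\tau$ until it touches the graph of $f$ from below, and we use the faces at the touching point.

A \emph{contact} is a pair $(p,\xi)$, where $p$ is an interior point of $P$ and $\xi$ lies in the convex hull of the gradients of the faces at $p$.
By Lemma~\ref{lem:lift}(c), there is a unique distribution $\lambda=\lambda(p,\xi)$ on the faces at $p$ with $\xi=\sum_F\lambda_Fg_F$.
An interior point $p$ \emph{sees} a point $q\in P$ if some segment from $p$ to $q$ lies in the interior of $P$, with the possible exception of $q$ itself.

\begin{lemma}\label{lem:lipschitz}
If $(p,\xi)$ and $(q,\eta)$ are contacts and $p$ sees $q$, then
$\tv\bigl(\lambda(p,\xi),\lambda(q,\eta)\bigr)\le\kappa\|\xi-\eta\|$.
\end{lemma}

\begin{proof}
For $\zeta\in\real^2$, let $\beta(\zeta)$ be the distribution on the points of $L$ given by the barycentric coordinates of $\zeta$ in a lattice triangle that contains it.
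A lattice triangle has height $\sqrt3/2$, so each of its three coordinates has a gradient of length $\kappa$.
When $\zeta$ moves within the triangle, the changes of the three coordinates sum to zero.
The total variation distance is then the largest absolute change of a coordinate, which is at most $\kappa$ times the distance moved.
Cutting the segment $\xi\eta$ at the lattice lines, we get
\[
\tv(\beta(\xi),\beta(\eta))\le\kappa\|\xi-\eta\|.
\]

The map $F\mapsto g_F$ sends $\lambda(p,\xi)$ to $\beta(\xi)$ and $\lambda(q,\eta)$ to $\beta(\eta)$.
It remains to show that this map is injective on the set of faces at $p$ or $q$.
Let $F$ be a face at $p$ and $F'$ a face at $q$ with $g_F=g_{F'}$.
Take a thin open convex neighborhood $B$ of the segment $pq$ in the interior of $P$.
The function $f-f_F$ is convex on $B$, and its gradient vanishes on the nonempty open sets $F\cap B$ and $F'\cap B$.
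Both sets therefore lie in the convex set where this function attains its minimum.
The interior of that set is connected, and it avoids $T$ because $f$ is affine there.
Hence $F=F'$.
\end{proof}

The polygon need not be convex, and we must make sure that the touching points do not end up on its boundary.
A \emph{cap} is a pair $(o,a)$ of an interior point and an affine function such that
\[
a(o)>f(o),\qquad\text{and}\qquad a(z)\le f(z)\ \text{ for every point $z\in\partial P$ that $o$ sees.}
\]
For a cap, let $U(o,a)$ be the set of points $x$ that $o$ sees and that satisfy $f(x)<a(x)$.
This is an open subset of the interior of $P$.
The map $\varphi$ is injective on it, because a point seen by $o$ is determined by its direction and distance from $o$.

\begin{lemma}\label{lem:cap}
For every cap $(o,a)$, the set $U=U(o,a)$ is convex.
In particular, any two of its points see each other.
The function $f-a$ attains its minimum over $U$, and $(p,\nabla a)$ is a contact for every minimum point~$p$.
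\end{lemma}

\begin{proof}
Let $R$ be the set of interior points that $o$ sees.
We identify $R$ with its image under $\varphi$, an open subset of the plane that is star-shaped around $o$.

Let $x,y\in U$, and choose $\eps>0$ with $f-a\le-\eps$ at $o$, $x$, and $y$.
By convexity, the same inequality holds on the segments $ox$ and $oy$.
For $0<s\le1$, let $K_s$ be the possibly degenerate plane triangle with corners $o$, $o+s(x-o)$, and $o+s(y-o)$.
Whenever $K_s\subseteq R$, convexity gives $f-a\le-\eps$ on $K_s$.
Let $s^*>0$ be the supremum of these values of $s$.

Suppose that some point of $K_{s^*}$ is not in $R$.
All earlier points on the ray from $o$ to this point lie in triangles $K_s$ with $s<s^*$.
So the ray ends in a boundary point $z$ that $o$ sees, and $f(z)-a(z)\le-\eps$ by continuity.
This contradicts the definition of a cap.
Thus $K_{s^*}\subseteq R$, and since $R$ is open, $s^*=1$.
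It follows that $K_1\subseteq U$, so $U$ is convex.

The function $f-a$ is convex and Lipschitz on the bounded open convex set $U$.
It extends to the closure of $U$ in the plane and attains a negative minimum at some point $w$.
The segment $ow$ lies in $U$, except possibly for $w$.
In $P$, it therefore ends in a point $p$ that $o$ sees and that satisfies $f(p)<a(p)$.
Hence $p\in U$, and the minimum is attained.

At a local minimum $p$ of $f-a$, the vector $\nabla a$ is a subgradient of $f$.
By Lemma~\ref{lem:lift}(c), it lies in the convex hull of the gradients of the faces at $p$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fractional}]
Let $\tau$ be a triangle.
If $h=f$ on $\tau$, then the interior of $\tau$ lies in a single face $F$, and we set $\lambda_\tau:=\delta_F$.

Otherwise, $f<h$ in the whole interior of $\tau$, by convexity.
Call a point $o\in\tau\setminus\partial P$ a \emph{base point} of $\tau$ if $f(o)<h(o)$.
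For every base point, $(o,a_\tau)$ is a cap.
Indeed, suppose that $o$ sees $z\in\partial P$.
By Lemma~\ref{lem:triang}, the function $h-a_\tau$ is convex on the segment $oz$ and nonnegative near $o$.
As it vanishes at $o$, it is nonnegative at $z$.
So $a_\tau(z)\le h(z)=f(z)$ by~\eqref{eq:hf}.

Fix an interior point $o_\tau$ of $\tau$, let $p_\tau$ minimize $f-a_\tau$ over $U(o_\tau,a_\tau)$, and set
\[
\lambda_\tau:=\lambda(p_\tau,\nabla a_\tau).
\]
All base points of $\tau$ belong to $U(o_\tau,a_\tau)$.
By Lemma~\ref{lem:cap},
\begin{equation}\label{eq:sees}
\text{every base point of $\tau$ sees $p_\tau$.}
\end{equation}
We now verify the inequality for each edge $e$ of $\Delta$.

\paragraph*{Case 1: $h=f$ on $e$.}
This includes all sides of $P$.
We claim that the relative interior of $e$ avoids $T$.
The restriction of $f$ to $e$ is affine, whereas it would have a breakpoint at any transversal crossing with $T$ and at any inner node.
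If $e$ overlapped an edge of $T$, it would contain an inner node at an end of that edge, since edges of $T$ do not pass through vertices of $P$.
This proves the claim, so the relative interior of $e$ lies in one face $F$.

For a triangle $\tau$ incident to $e$, we have
\begin{equation}\label{eq:half}
\tv(\lambda_\tau,\delta_F)\le\kappa\|\nabla a_\tau-g_F\|.
\end{equation}
If $h=f$ on $\tau$, both sides are zero.
Otherwise, choose an interior point $o$ of $\tau$ that lies in $F$.
Then $(o,g_F)$ is a contact with $\lambda(o,g_F)=\delta_F$, and \eqref{eq:half} follows from \eqref{eq:sees} and Lemma~\ref{lem:lipschitz}.

If $e$ is a side, \eqref{eq:half} is the desired inequality.
Suppose that $e$ is a diagonal between $\tau$ and $\tau'$.
The functions $a_\tau-f_F$ and $a_{\tau'}-f_F$ vanish on $e$, and by~\eqref{eq:hf} they are nonnegative on $\tau$ and $\tau'$, respectively.
Their gradients are thus perpendicular to $e$ and point to opposite sides.
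Hence
\[
\|\nabla a_\tau-g_F\|+\|\nabla a_{\tau'}-g_F\|=\omega_e,
\]
and it suffices to add the inequalities~\eqref{eq:half} for $\tau$ and $\tau'$.

\paragraph*{Case 2: $h>f$ somewhere on $e$.}
Then $e$ is a diagonal between two triangles $\tau$ and $\tau'$.
By convexity, its midpoint $o$ satisfies $\eps:=h(o)-f(o)>0$, so $o$ is a base point of both triangles.
Choose an integer $n$ with $|a_\tau-a_{\tau'}|<n\eps$ on $P$, and put
\[
a_i:=\Bigl(1-\frac in\Bigr)a_\tau+\frac in\,a_{\tau'},\qquad i=0,\dots,n.
\]
The conditions for a cap at $o$ are preserved under convex combinations, so each $(o,a_i)$ is a cap.
Let $p_i$ minimize $f-a_i$ over $U(o,a_i)$, and let $\mu_i:=\lambda(p_i,\nabla a_i)$.

We have $f(p_i)-a_i(p_i)\le f(o)-a_i(o)=-\eps$, while $|a_{i+1}-a_i|<\eps$.
Hence $p_i\in U(o,a_{i+1})$, and so $p_i$ sees $p_{i+1}$.
Lemma~\ref{lem:lipschitz} gives $\tv(\mu_i,\mu_{i+1})\le\kappa\omega_e/n$.

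By~\eqref{eq:sees}, the point $p_\tau$ lies in $U(o,a_0)$, so it sees $p_0$.
The two contacts have the same gradient, and Lemma~\ref{lem:lipschitz} gives $\mu_0=\lambda_\tau$.
In the same way, $\mu_n=\lambda_{\tau'}$.
Summing over $i$ yields $\tv(\lambda_\tau,\lambda_{\tau'})\le\kappa\omega_e$.
\end{proof}

\subsection{Rounding the coloring}

Any two distributions $\mu,\nu$ are the marginals of a pair of random variables that differ with probability exactly $\tv(\mu,\nu)$.
Fix such a coupling of $\lambda_\tau$ and $\lambda_{\tau'}$ for each edge $\tau\tau'$ of the dual tree.
Root the dual tree anywhere, and draw a color for the root from its distribution.
Then draw the color of every other node from the coupling with its parent, conditioned on the color of the parent.
By induction, the color of each node $\tau$ has the distribution $\lambda_\tau$.
In particular, the outer node of a side $e$ always gets the color $F(e)$.

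Let $E$ be the set of edges of $\Delta$ that separate nodes of different colors.
By Lemmas~\ref{lem:fractional} and~\ref{lem:sum}, the expected total length of $E$ is at most
\[
\sum_e\kappa\,\omega_e|e|=\kappa|T|.
\]
We fix an outcome in which the length of $E$ is at most $\kappa|T|$.

Suppose that two leaves $s$ and $t$ of $T$ are not connected by edges of $E$.
Then the plane graph $\Delta$ has an inclusion-minimal edge cut that separates $s$ from $t$ and is disjoint from $E$.
This cut is dual to a simple cycle of the planar dual graph.
The triangles form a tree, so the cycle passes through the outer face.
It thus gives a path in the dual tree between the outer nodes of two sides $e$ and $e'$, which lie on different arcs of $\partial P\setminus\{s,t\}$.
The path crosses no edge of $E$.
All its nodes therefore have the same color, and $F(e)=F(e')$.
On the other hand, the path from $s$ to $t$ in $T$ separates these two boundary arcs in the disk $P$, so $F(e)\ne F(e')$.

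This contradiction shows that all leaves lie in one component of $E$.
A spanning tree of that component is the required tree $\bar T$, and Theorem~\ref{thm:tree} is proved.\qed

\medskip
As an illustration, let $P$ be the unit square and $T$ its Steiner minimal tree with a horizontal middle edge.
After adding an affine function to $f$, the top and bottom faces have gradients $(0,\pm\frac12)$, the right and left faces have gradients $(\pm\frac{\sqrt3}2,0)$, and $h$ is constant.
The weights are $\frac12$ on the horizontal sides, $\frac{\sqrt3}2$ on the vertical sides, and $0$ on the diagonal.
They add up to $|T|=1+\sqrt3$.
The two triangles get the same color, top or bottom with equal probability, and $\bar T$ consists of three sides of the square.

\section{Approximation}\label{sec:approx}

\subsection{Upper bound $2/\sqrt3$}

\begin{theorem}\label{thm:main}
Every network $X$ is carried by an anchored graph $H$ with $|H|\le\frac2{\sqrt3}|X|$.
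\end{theorem}

\begin{proof}
We may treat the components of $X$ separately and take the union of the resulting graphs.
So let $X$ be connected, and take the drawing $\gamma\colon\Gamma\to D$ of Lemma~\ref{lem:trees}.
If it has length zero, $H$ needs no edges.
Otherwise, each piece that is a segment becomes an edge of $H$.
We unfold every other piece by Lemma~\ref{lem:unfold} to a Steiner tree $T$ in an immersed polygon $P$, and we apply Theorem~\ref{thm:tree}.
The map $\varphi$ sends the edges of $\bar T$ to free segments between anchors, which we add to $H$.
The pieces have total length at most $|X|$, so $|H|\le\kappa|X|$.

Since $P$ is a disk, the path between two leaves in $T$ is homotopic in $P$ to the path between the same leaves in $\bar T$.
The map $\varphi$ turns this into a homotopy in $D$.
After removing backtracking, every walk in $\Gamma$ between pinned nodes is a concatenation of leaf-to-leaf paths of pieces.
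The same holds for closed walks, read cyclically, because the pieces are trees.
The image of every such walk is therefore homotopic to a walk in $H$.
As the drawing is admissible, $H$ carries $X$.
\end{proof}

A network or an anchored graph \emph{separates} two objects if their interiors lie in different components of its complement in the plane.

\begin{theorem}\label{thm:fence}
For every network $X$, there is an anchored graph of length at most $\frac2{\sqrt3}|X|$ that separates every pair of objects separated by $X$.
In particular, every instance of GEOMETRIC $k$-CUT satisfies
\[
|F_{\mathcal A}|\le\frac2{\sqrt3}\,|F^\star|.
\]
\end{theorem}

\begin{proof}
Let $H$ be the graph of Theorem~\ref{thm:main}, and let $p$ and $q$ be interior points of two objects that $X$ separates.
They lie in different faces of the plane graph $X$, so some cycle of $X$ encloses exactly one of them.
This cycle has different winding numbers around $p$ and $q$, and a homotopy through free points preserves both numbers.
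By (C2), some closed walk in $H$ has different winding numbers around $p$ and $q$.
Hence $H$ separates the two objects.

For the second claim, let $N$ be the set of corners and take $X=F^\star$.
(An optimal fence consists of free segments even if curves are allowed~\cite[Section~2]{AGLR}.)
Then $H$ is a fence contained in $\mathcal A$.
\end{proof}

\begin{theorem}\label{thm:steiner}
Let $S$ be a finite set of free points, and let $X$ be a connected network that contains $S$.
There is a tree of free segments that connects $S$, has all its vertices in $S$ or at corners of objects, and has length at most $\frac2{\sqrt3}|X|$.
In particular, a minimum spanning tree of a finite point set in the plane is at most $2/\sqrt3$ times as long as its Steiner minimal tree.
\end{theorem}

\begin{proof}
Let $N$ consist of $S$ and the corners, and apply Theorem~\ref{thm:main}.
By (C1), the set $S$ lies in one component of $H$, and we take a spanning tree of this component.
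Without objects we have $N=S$, so the result is a spanning tree of $S$.
\end{proof}

\subsection{Lower bound}

The three corners of an equilateral triangle with side length $1$ have a Steiner tree of length $\sqrt3$, while their spanning trees have length $2$.
Hence Theorems~\ref{thm:main} and~\ref{thm:steiner} are tight.
The Steiner ratio, which is the reciprocal of the worst-case factor, equals $\sqrt3/2$ both with and without obstacles.

For every $\eps>0$, Abrahamsen et al.~\cite[Section~5.2]{AGLR} construct an instance of GEOMETRIC $3$-CUT with $|F_{\mathcal A}|/|F^\star|\ge2/\sqrt3-\eps$.
Together with Theorem~\ref{thm:fence}, this shows that the supremum of $|F_{\mathcal A}|/|F^\star|$ over all instances is exactly $2/\sqrt3$.
Three colors already give this value, and more colors cannot increase it.

\subsection{Computing a short fence}

Finding $F_{\mathcal A}$ reduces to the multiway cut problem with $k$ terminals in a graph of polynomial size.
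This graph is the dual of $\mathcal A$ with one additional vertex per color~\cite[Section~5.3]{AGLR}.
By Theorem~\ref{thm:fence}, an $\alpha$-approximate multiway cut gives a fence of length at most $\frac2{\sqrt3}\alpha|F^\star|$, in place of the bound $\frac43\alpha|F^\star|$ in~\cite{AGLR}.
C\u{a}linescu et al.~\cite{CKR} achieve $\alpha=3/2-1/k$ deterministically.
Sharma and Vondr\'ak~\cite{SV} achieve $\alpha=1.2965$ with a randomized algorithm, and further improvements such as those in~\cite{BHPZ} carry over in the same way.

\begin{theorem}
GEOMETRIC $k$-CUT can be approximated in polynomial time within a factor of $\sqrt3-\frac{2}{\sqrt3\,k}$ deterministically, and within an expected factor of $1.498$ by a randomized algorithm.\qed
\end{theorem}

\begin{thebibliography}{99}

\bibitem{AGLR}
M.~Abrahamsen, P.~Giannopoulos, M.~L\"offler, and G.~Rote.
Geometric multicut.
arXiv:1902.04045, 2019; section numbers refer to this version.
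Journal version in \emph{Discrete Comput. Geom.} 64:575--607, 2020.

\bibitem{AAKB}
O.~Aichholzer, F.~Aurenhammer, H.~Krasser, and P.~Brass.
Pseudotriangulations from surfaces and a novel type of edge flip.
\emph{SIAM J. Comput.} 32:1621--1653, 2003.

\bibitem{BHPZ}
J.~Brakensiek, N.~Huang, A.~Potechin, and U.~Zwick.
Improved approximation algorithms for multiway cut by large mixtures of new and old rounding schemes.
arXiv:2603.28700, 2026.

\bibitem{CKR}
G.~C\u{a}linescu, H.~Karloff, and Y.~Rabani.
An improved approximation algorithm for multiway cut.
\emph{J. Comput. Syst. Sci.} 60:564--574, 2000.

\bibitem{CW}
D.~Z. Chen and X.~Wu.
Efficient algorithms for $k$-terminal cuts on planar graphs.
\emph{Algorithmica} 38:299--316, 2004.

\bibitem{CG}
F.~R.~K. Chung and R.~L. Graham.
A new bound for Euclidean Steiner minimal trees.
\emph{Ann. New York Acad. Sci.} 440:328--346, 1985.

\bibitem{DH}
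D.-Z. Du and F.~K. Hwang.
A proof of the Gilbert--Pollak conjecture on the Steiner ratio.
\emph{Algorithmica} 7:121--135, 1992.

\bibitem{GP}
E.~N. Gilbert and H.~O. Pollak.
Steiner minimal trees.
\emph{SIAM J. Appl. Math.} 16:1--29, 1968.

\bibitem{IKMS}
N.~Innami, B.~H. Kim, Y.~Mashiko, and K.~Shiohama.
The Steiner ratio conjecture of Gilbert--Pollak may still be open.
\emph{Algorithmica} 57:869--872, 2010.

\bibitem{IT94}
A.~O. Ivanov and A.~A. Tuzhilin.
\emph{Minimal Networks: The Steiner Problem and Its Generalizations}.
CRC Press, 1994.

\bibitem{IT12}
A.~O. Ivanov and A.~A. Tuzhilin.
The Steiner ratio Gilbert--Pollak conjecture is still open.
\emph{Algorithmica} 62:630--632, 2012.

\bibitem{Ke}
Y.~Ke, T.~Huang, Y.~Shu, D.~He, J.~Gai, and L.~Wang.
Towards solving the Gilbert--Pollak conjecture via large language models.
In \emph{Proc. ICML}, 2026. arXiv:2601.22365.

\bibitem{Max}
J.~C. Maxwell.
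On reciprocal figures and diagrams of forces.
\emph{Philos. Mag.} (4) 27:250--261, 1864.

\bibitem{Raz}
M.~Razaghpour.
\emph{The Steiner Ratio for the Obstacle-Avoiding Steiner Tree Problem}.
Master's thesis, University of Waterloo, 2008.

\bibitem{SV}
A.~Sharma and J.~Vondr\'ak.
Multiway cut, pairwise realizable distributions, and descending thresholds.
In \emph{Proc. 46th STOC}, pages 724--733, 2014.

\end{thebibliography}

\end{document}
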